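\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\pa}{\partial}
\newcommand{\im}{\mathrm i}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

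\title{\bf Splitting of all the McLean curves and\\ infinitely many isolas for Stokes waves in deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
Three-dimensional perturbations of a Stokes wave of small amplitude $\e$ in deep water resonate along the McLean curves $\cM^{(p)}$, $p\ge2$. Berti, Maspero and Radakovic proved that these resonances produce instability for $p=2,3$. We prove that they do so for every $p$, all around the curve. The two perturbed McLean curves never meet, and for $p\ge3$ the growth rate on the central curve between them has exact order $|\e|^p(\al^{2p}+\e^2)$, where $\al$ is the transverse wave number. In particular, for every $p\geq 3$ the $p$-th longitudinal isola exists, with growth rate asymptotic to $\sqrt{p^2-1}\,|\e|^{p+2}/(4\,p!)$. We then remove the smallness assumption and prove that \emph{every} regular Stokes wave in deep water has infinitely many isolas. The main tools are a Riccati equation with positive coefficients for the Dirichlet--Neumann operator and a reduction of the high-frequency spectrum to Hill's equation.

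{\footnotesize\tableofcontents}

\section{Introduction}

Stokes waves are periodic gravity waves which travel without change of shape and do not depend on the transverse variable. Their instability under long longitudinal waves, observed by Benjamin and Feir \cite{BF}, was proved in \cite{BrM,NS} and fully described in deep water in \cite{BMV1}. Numerical work has revealed two further phenomena. McLean \cite{Mc} found bands of three-dimensional instability along a sequence of resonant curves. Deconinck and Oliveras \cite{DO} found longitudinal instabilities of high frequency, whose spectra are small ``isolas'' along the imaginary axis, and conjectured that there are infinitely many of them.

\smallskip

Let $\cL(\al,\mu,\e)$ be the linearized water waves operator at the Stokes wave of amplitude $\e$ in deep water, acting on perturbations with transverse wave number $\al$ and Floquet exponent $\mu$, see \eqref{L}. At $\e=0$ two of its purely imaginary eigenvalues collide when $(\al,\mu)$ lies on a McLean curve $\cM^{(p)}$, $p\ge2$. Berti, Maspero and Radakovic \cite{BMR} showed that, for small $\e$, these eigenvalues $\lambda^{(p)}_\pm$ have nonzero real part exactly in the region $\cU^{(p)}_\e$ lying between two perturbed curves $\cM^{(p)}_\pm(\e)$. They proved that the two curves are disjoint for $p=2$. For $p=3$, using the computation of Creedon, Nguyen and Strauss \cite{CNS} at one point, they proved that the curves meet at most finitely many times. For $p\geq4$ it was not known whether $\cU^{(p)}_\e$ is empty. For three-dimensional instability in finite depth we refer to \cite{JRSY}.

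In the longitudinal case $\al=0$, formal expansions of the first isolas are given in \cite{CDT}. The first isola was constructed in \cite{HY} in finite depth and in \cite{BMV2} in deep water. Berti, Corsi, Maspero and Ventura \cite{BCMV} obtained any prescribed finite number of isolas, for sufficiently small waves in non-exceptional finite depths. They also showed that the coefficient on which their proof rests vanishes in deep water for every $p$, and conjectured that at such degenerate depths the $p$-th isola exists and has size $\e^{p+2}$.

\begin{itemize}
\item {\sc Questions:} {\it Does every McLean curve split? Can the two perturbed curves touch? Does one given Stokes wave have infinitely many isolas?}
\end{itemize}

Our first result answers the first two questions. We write $f\simeq g$ if $f/g$ lies between two positive constants. In Part \ref{part1} the constants depend only on $p$.

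\begin{theorem}\label{T1}{\bf (Complete splitting)}
For every $p\ge3$ there is $\e^{(p)}>0$ such that, for $0<|\e|\le\e^{(p)}$,
\[
\cM^{(p)}_+(\e)\cap\cM^{(p)}_-(\e)=\emptyset ,
\]
and $\cU^{(p)}_\e$ is an open annulus. It contains the closed analytic curve $\cT^{(p)}(\e)$ of Theorem \ref{known}, and
\begin{equation}\label{rate}
\Re\lambda^{(p)}_+(\al,\mu,\e)\simeq|\e|^p\big(\al^{2p}+\e^2\big)\qquad\text{for all }(\al,\mu)\in\cT^{(p)}(\e).
\end{equation}
\end{theorem}

On the axis $\al=0$ we obtain the exact constant.

\begin{theorem}\label{T2}{\bf (Longitudinal isolas of any order)}
Let $p\ge3$ and $0<|\e|\le\e^{(p)}$. As $\mu$ crosses the interval in which $\cU^{(p)}_\e$ meets $\{\al=0,\ \mu>0\}$, the eigenvalues $\lambda^{(p)}_\pm(0,\mu,\e)$ describe a simple closed curve on which
\begin{equation}\label{ellipse}
(\Re\lambda)^2+\frac{(\Im\lambda-y_\e)^2}{p^2}=\Big(\frac{\sqrt{p^2-1}}{4\,p!}\,\e^{p+2}\Big)^2\big(1+O(\e)\big),\qquad y_\e=\frac{p^2-1}{4}+O(\e^2).
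\end{equation}
\end{theorem}

Since $\e^{(p)}$ depends on $p$, Theorem \ref{T2} provides only finitely many isolas for each wave. The next result answers the third question, with no restriction on the amplitude.

\begin{theorem}\label{T3}{\bf (Infinitely many isolas)}
For every regular Stokes wave in deep water (Definition \ref{def}), the unstable longitudinal spectrum
\[
\bigcup_{\mu\in\R}\operatorname{spec}\cL(0,\mu)\cap\{\Re\lambda>0\}
\]
has infinitely many bounded connected components, along which $\Im\lambda\to+\infty$. For every $\delta>0$, infinitely many of them contain an eigenvalue with $\Re\lambda\ge e^{-\delta\Im\lambda}$.
\end{theorem}

Some comments are in order.
\\[1mm]
{\sc 1. Relation with the conjectures.} Theorem \ref{T1}, with the case $p=2$ of \cite{BMR}, settles the splitting problem for all $p$. The disjointness is new already for $p=3$. Theorem \ref{T2}, with the case $p=2$ of \cite{BMV2}, proves the conjecture of \cite{BCMV} in infinite depth. Theorem \ref{T3} proves the conjecture of \cite{DO} in infinite depth, an isola being understood as a bounded component of the unstable spectrum. To our knowledge, no single Stokes wave was previously known to have infinitely many isolas.
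\\[1mm]
{\sc 2. What is not claimed.} We do not prove that $\e^{(p)}$ can be chosen independent of $p$. Likewise, Theorem \ref{T3} says that infinitely many resonances of a given wave are unstable, not that all of them are.

\smallskip

We now describe the proofs. Both parts use as independent variable the time spent by a fluid particle along the free surface. In this variable the transport term has constant coefficients, and the Taylor coefficient $A$ appears as in the Lagrangian formulation of Wu \cite{Wu}.
\\[1mm]
$\bullet$ {\sc Positivity.} As observed in \cite{BCMV}, the coupling of order $\e^p$ depends only on the maximal harmonics of the wave, which in deep water can be summed in closed form, cf.\ \cite{U}. In Part \ref{part1} we show that the corresponding part of the Dirichlet--Neumann operator solves a Riccati equation. The coupling then becomes a sum of terms of one sign, which vanishes only at $\al=0$. There the term of order $\e^{p+2}$ is a single Fourier coefficient of $1/A$, and it has the same sign. Formally, this term is a degenerate case of the one-dimensional scattering amplitudes of \cite{ACUZZ}, which we do not use.
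\\[1mm]
$\bullet$ {\sc Hill's equation.} In Part \ref{part2} we show that, near the $p$-th resonance, the longitudinal problem differs from a Hill equation by $O(e^{-\delta_0p^2})$ for some $\delta_0>0$. Every gap of the Hill equation which is larger than this error produces an isola.
\\[1mm]
$\bullet$ {\sc Continuation below the trough.} An identity of McKean and Trubowitz \cite{MT} expands $\sqrt A$ in squared eigenfunctions, with coefficients bounded by the gaps. We continue this identity analytically below the trough, where $A$ tends to a constant at a doubly exponential rate. This is incompatible with Gaussian decay of the gaps.

\section{Main results}

\subsection{Stokes waves and the linearized operator}

We normalize gravity to $1$ and the period to $2\pi$.

\begin{definition}\label{def}{\bf (Regular Stokes wave)}
A regular Stokes wave of speed $c>0$ is a conformal map $Z$ of $\{\Im w<0\}$ onto the region below a graph, with $Z(w)-w$ bounded, $2\pi$-periodic and not constant, such that:
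\begin{itemize}
\item[(i)] $Z$ extends holomorphically across $\R$, and $\Re Z'>0$ on $\R$;
\item[(ii)] Bernoulli's law $c^2|Z'|^{-2}+2\Im Z=c^2$ holds on $\R$;
\item[(iii)] the graph is symmetric about the vertical line through one of its lowest points.
\end{itemize}
\end{definition}

By Lewy's theorem \cite{Le}, this includes every wave of the classical global branch except the extreme one, see \cite{To}. For $w=x\in\R$ we set
\begin{equation}\label{rhoA}
\rho:=\frac{c}{|Z'|^2},\qquad A:=\frac{Z'}{c}-\im\rho\frac{Z''}{Z'} .
\end{equation}
Differentiating (ii) and using $\overline{Z'}=c/(\rho Z')$, we get
\begin{equation}\label{ode}
c\rho'=-2\Im Z'=\im Z'-\frac{\im c}{\rho Z'} .
\end{equation}
Hence $\Im A=c^{-1}\Im Z'+\rho'/2=0$. The pressure $\frac{c^2}2(1-|Z'|^{-2})-\Im Z$ is superharmonic, vanishes on $\R$, is positive at great depth, and has inward normal derivative $cA$. Thus $A>0$ by Hopf's lemma. The \emph{Lagrangian time} and its period are
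\[
\tau(x):=\int_0^x\frac{dx'}{\rho(x')},\qquad P:=\tau(2\pi).
\]

Let $L^2_\mu$, $H^1_\mu$ be the spaces of functions with $f(x+2\pi)=e^{2\pi\im\mu}f(x)$. In the good unknown and in conformal coordinates, the linearized operator is, see \cite{NS} and \cite[Section 2]{BMR},
\begin{equation}\label{L}
\cL(\al,\mu)=\begin{pmatrix}\pa_x\circ\rho&\cG(\al)\\-\rho A&\rho\,\pa_x\end{pmatrix}:(H^1_\mu)^2\to(L^2_\mu)^2 .
\end{equation}
Here $\cG(\al)$ maps the boundary value of a bounded solution of $\Delta\Phi=\al^2\Phi$ in the fluid to the outward normal derivative of $\Phi\circ Z$. It is self-adjoint, and $\cG(0)=|D|$ with $D=-\im\pa_x$. The spectrum of $\cL$ is invariant under $\lambda\mapsto-\bar\lambda$.

The operator \eqref{L} is the one of \cite{BMR} conjugated by $e^{\im\mu x}$. Indeed the velocity $(V,B)$ at the surface satisfies $c-V-\im B=\pa_\tau Z=c/\overline{Z'}$, and \eqref{rhoA} gives $\pa_\tau^2Z+\im=\im A\,\pa_\tau Z$. Therefore the coefficients $1+p_\e$ and $1+a_\e$ of \cite{BMR} equal $\rho$ and $\rho A$.

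\subsection{The coupling near the McLean curves}

Consider the small waves with a crest at $x=0$, for which
\begin{equation}\label{small}
Z=w+\im\e e^{-\im w}+O(\e^2),\qquad c=1+\tfrac12\e^2+O(\e^4).
\end{equation}
Fix $p\ge3$ and put, for $n\in\Z$,
\[
k_n:=\mu-\lceil p/2\rceil+n,\qquad\kappa_n:=(k_n^2+\al^2)^{1/2},\qquad\Omega_n:=\sqrt{\kappa_n}.
\]
The eigenvalues at $\e=0$ are $\im(k_n\pm\Omega_n)$. The McLean curve is $\cM^{(p)}=\{\Omega_0+\Omega_p=p\}$, where $k_0+\Omega_0=k_p-\Omega_p$. It meets $\{\al=0\}$ at two points, exchanged by the reflection of $\mu$ which maps $(k_0,k_p)$ to $(-k_p,-k_0)$. At one of them, $(0,\mu_*)$,
\begin{equation}\label{tip}
k_0=\tfrac14(p-1)^2\ge1,\qquad k_p=\tfrac14(p+1)^2,\qquad\sigma_*:=k_0+\Omega_0=\tfrac14(p^2-1).
\end{equation}
We use the following reduction, which is contained in \cite[Sections 2.3, 6 and 7]{BMR}.

\begin{theorem}[\cite{BMR}]\label{known}
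For $(\al,\mu)$ in a neighborhood of $\cM^{(p)}$ and $\e$ small, the spectral subspace of the two colliding eigenvalues has a basis
\[
h_+=\frac{e^{\im k_px}}{\sqrt{2\Omega_p}}\binom{\im\Omega_p}{1}+O(\e),\qquad h_-=\frac{e^{\im k_0x}}{\sqrt{2\Omega_0}}\binom{-\im\Omega_0}{1}+O(\e)\qquad\text{in }(H^1_\mu)^2
\]
such that $\cL h_+=-\im\fa h_++\im\fb h_-$ and $\cL h_-=-\im\fb h_++\im\fc h_-$. The functions $\fa,\fb,\fc$ are real and
\[
\fa=-(k_p-\Omega_p)+O(\e^2),\qquad\fc=k_0+\Omega_0+O(\e^2),\qquad\fb=\fb_p(\al,\mu)\e^p+O(\e^{p+2}),
\]
with remainders bounded in the Lipschitz norm in $(\al,\mu)$. With $T:=\fa+\fc$, the eigenvalues are
\begin{equation}\label{eig}
\lambda^{(p)}_\pm=\tfrac\im2(\fc-\fa)\pm\tfrac12\sqrt{4\fb^2-T^2}.
\end{equation}
The sets $\cT^{(p)}(\e):=\{T=0\}$ and $\cM^{(p)}_\pm(\e):=\{2\fb\pm T=0\}$ are simple closed analytic curves, $O(\e^2)$-close to $\cM^{(p)}$. The region $\cU^{(p)}_\e:=\{|T|<2|\fb|\}$ is the symmetric difference of the interiors of $\cM^{(p)}_\pm(\e)$. Both $T$ and $\fb$ are invariant under the above reflection of $\mu$.
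\end{theorem}

By symmetry it suffices to study half of the curve. We regard the frequency $\sigma\in\R$ as a third parameter, and let $\cN\subset\R^3$ be a small compact neighborhood of
\[
\Gamma:=\{(\al,\mu,\sigma):\ (\al,\mu)\in\cM^{(p)},\ k_0+k_p\ge0,\ \sigma=k_0+\Omega_0\}.
\]
The only point of $\Gamma$ with $\al=0$ is $(0,\mu_*,\sigma_*)$. Set
\[
q_n:=\kappa_n-k_n,\qquad r_n:=\kappa_n+k_n,\qquad d_n:=\kappa_n-(k_n-\sigma)^2,
\]
so that $q_nr_n=\al^2$. For $0\le n<m\le p$ define $S_{mn}$, by induction on $m-n$, through
\begin{equation}\label{rec}
(q_m+r_n)S_{mn}=\al^2\delta_{m,n+1}+\sum_{n<l<m}S_{ml}S_{ln},
\end{equation}
and let
\begin{equation}\label{F0}
F_0:=\sum_{j\geq1}\ \sum_{0=n_0<n_1<\dots<n_j=p}\frac{S_{n_jn_{j-1}}\cdots S_{n_1n_0}}{d_{n_1}\cdots d_{n_{j-1}}} .
\end{equation}

\begin{theorem}\label{T4}{\bf (Coupling coefficient)}
On $\cN$ we have $F_0\simeq\al^{2p}$. There is a real Lipschitz function $F_2$ on $\cN$ with
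\begin{equation}\label{F2}
F_2(0,\mu_*,\sigma_*)=\frac{p^2-1}{4\,p!}
\end{equation}
such that, for $\e\neq0$ small and $(\al,\mu)\in\cT^{(p)}(\e)$ with $k_0+k_p\ge0$,
\begin{equation}\label{b}
\fb(\al,\mu,\e)=-\frac{\e^p\,(F_0+\e^2F_2)}{2\sqrt{\Omega_0\Omega_p}}\,\big(1+O(\e)\big),
\end{equation}
where $F_0,F_2$ are evaluated at $\sigma=\fc(\al,\mu,\e)$.
\end{theorem}

In particular $\fb_p=-F_0/(2\sqrt{\Omega_0\Omega_p})$ on $\Gamma$. For $p=3$ and $\mu=1$, the mirror image of the point $\mu=0$ studied in \cite{CNS}, this gives $|\fb_3|\approx0.4948$, in agreement with the value found there. Formula \eqref{F2} does not extend to $p=2$, because its proof uses $k_0\ge1$.

\part{McLean instabilities of any order}\label{part1}

In this part we prove Theorem \ref{T4} and deduce Theorems \ref{T1} and \ref{T2}.

\section{Maximal harmonics in Lagrangian time}

The functions $Z-x$, $\rho$, $A$ and the speed $c$ are analytic in $\e$. Their Taylor coefficients of order $\ell$ contain only harmonics $e^{\im jx}$ with $|j|\le\ell$ and $j-\ell$ even, see \cite{BCMV} and \cite[Section 2 and Appendix A]{BMR}. In other words, their Taylor series are formal power series in $u:=\e e^{\im x}$ and $\bar u:=\e e^{-\im x}$. Set
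\[
\nu:=2\pi/P,\qquad\xi:=\nu\tau,\qquad\zeta:=\e e^{\im\xi},\qquad\bar\zeta:=\e e^{-\im\xi}.
\]
Then $\nu$ is a series in $\e^2=u\bar u=\zeta\bar\zeta$, and $\xi-x$ is a series in $u,\bar u$ without constant term. Hence $(u,\bar u)\mapsto(\zeta,\bar\zeta)$ is an invertible formal change of variables, and $\bar u/\bar\zeta$ is an invertible series. We write $f\equiv g$ when the Taylor series agree modulo $\bar\zeta$, and $f\equiv_2g$ when they agree modulo $\bar\zeta^2$. Both relations are preserved by differentiation.

\begin{lemma}\label{wave}{\bf (Expansion of the wave)}
We have
\[
\nu\equiv1,\qquad\Re Z\equiv\xi+\tfrac\im2\zeta,\qquad\Im Z\equiv\tfrac12\zeta,\qquad A^{-1}\equiv_21+\e^2\big(\tfrac12-e^{\zeta}\big).
\]
\end{lemma}

\begin{proof}
The function $Z'-1$ has only negative harmonics in $x$, so its monomials $u^a\bar u^b$ have $b>a$. With \eqref{small}, this gives $Z'\equiv_21+\bar u$, $Z''\equiv_2-\im\bar u$ and $Z\equiv x$. Also $c\equiv\nu\equiv1$.

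Since $\rho\pa_x=\nu\pa_\xi$, equation \eqref{ode} gives $\pa_\xi\rho\equiv\im(\rho-1)$. As $\rho=1-u-\bar u+O(\e^2)$, this forces $\rho\equiv1-\zeta$. Hence $\pa_\xi x\equiv1-\zeta$ and $x\equiv\xi+\im\zeta$. Bernoulli's law gives $\Im Z=\frac12(c^2-c\rho)\equiv\frac12\zeta$, and $\Re Z=Z-\im\Im Z$.

Finally $\bar u=\bar\zeta e^{\im(\xi-x)}\equiv_2\bar\zeta e^\zeta$, so that by \eqref{rhoA}
\[
A\equiv_2(1+\bar u)(1-\tfrac12\e^2)-\rho\bar u\equiv_21-\tfrac12\e^2+\zeta\bar u\equiv_21+\e^2\big(e^\zeta-\tfrac12\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{signs}{\bf (Signs)}
If $\cN$ is small enough, then on $\cN$ we have $d_n\simeq1$ for $0<n<p$, $|d_n|\simeq1$ for $n\ne0,p$ with $|n|\le p+2$, and $q_m+r_n\simeq1$ for $0\le n<m\le p$. Consequently $S_{mn}\simeq\al^{2(m-n)}$ and $F_0\simeq\al^{2p}$.
\end{lemma}

\begin{proof}
By compactness it suffices to check the signs on $\Gamma$. We have $|\Omega_{n+1}-\Omega_n|\le|\kappa_{n+1}-\kappa_n|^{1/2}\le1$, with equality throughout only if $\kappa_n\kappa_{n+1}=0$. So the sequences $k_n\pm\Omega_n$ are nondecreasing, and strictly increasing if $\al\neq0$. At the point \eqref{tip}, $k_n+\Omega_n$ is strictly increasing for $n\ge-1$, and $k_n-\Omega_n$ is strictly increasing for $n\ge0$. Thus, on $\Gamma$, $k_n+\Omega_n-\sigma$ has the sign of $n$, and $k_n-\Omega_n-\sigma$ has the sign of $n-p$. Their product is $-d_n$.

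Next, $q_m,r_n>0$ if $\al\ne0$, while at \eqref{tip} we have $q_m=0$ and $r_n=2k_n>0$. The last assertion follows from \eqref{rec} by induction, and from \eqref{F0}.
\end{proof}

In the rest of this part we use the variable $\xi$, the scalar product $(f,g)=\frac1{2\pi}\int_0^{2\pi}f\bar g\,d\xi$, and the notation
\[
D_\xi:=-\im\pa_\xi,\qquad e_n:=e^{\im k_n\xi},\qquad G:=\rho\,\cG(\al).
\]
The operator $G$ is symmetric for this scalar product. It is bounded from $H^1_\mu$ to $L^2_\mu$, uniformly on $\cN$ and for small $\e$, by \cite[Section 2.4]{BMR}. Note that $\zeta^a\bar\zeta^be_n=\e^{a+b}e_{n+a-b}$. For operators which map each $e_n$ to $e_n$ times a series in $\zeta,\bar\zeta$, reduction modulo $\bar\zeta$ or $\bar\zeta^2$ is compatible with composition.

\begin{lemma}\label{DN}{\bf (Dirichlet--Neumann operator)}
For every $n$ and $N$, uniformly on $\cN$,
\[
Ge_n=e_n\sum_{a+b<N}g_{ab}(n)\,\zeta^a\bar\zeta^b+O(\e^N)\qquad\text{in }L^2_\mu,
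\]
where the $g_{ab}(n)$ are real polynomials in $k_n$ and finitely many $\kappa_j$, and $g_{00}(n)=\kappa_n$. Moreover:
\begin{itemize}
\item[(i)] $g_{a0}(n)=-S_{n+a,n}$ for $0\le n<n+a\le p$;
\item[(ii)] if $\al=0$ and $k_0\ge1$, then $(G-\nu D_\xi)e_n\equiv_20$ for all $n\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $E_n:=\exp(\im k_n\Re Z+\kappa_n\Im Z)$ is the boundary value of a bounded solution of $\Delta\Phi=\al^2\Phi$. By the Cauchy--Riemann equations,
\begin{equation}\label{GE}
GE_n=\nu\big(\kappa_n\,\pa_\xi\Re Z-\im k_n\,\pa_\xi\Im Z\big)E_n .
\end{equation}
Both $E_n/e_n$ and $GE_n/e_n$ are series in $\zeta,\bar\zeta$. Their coefficients are real, because $\Re Z$ is odd and $\Im Z$ is even. Since $E_n/e_n$ has constant term $1$, we can invert order by order and obtain
\begin{equation}\label{inv}
e_n=\sum_{a+b<N}t_{ab}(n)\,\e^{a+b}E_{n+a-b}+O(\e^N)\qquad\text{in }H^1_\mu,
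\end{equation}
with coefficients $t_{ab}(n)$ of the same polynomial type. Applying $G$ proves the expansion.

(i) By Lemma \ref{wave} and \eqref{GE},
\[
E_n\equiv e_ne^{q_n\zeta/2},\qquad GE_n\equiv(\kappa_n-\tfrac12q_n\zeta)E_n,\qquad D_\xi E_n\equiv(k_n+\tfrac12q_n\zeta)E_n .
\]
So $R:=G+D_\xi$ satisfies $RE_n\equiv r_nE_n$, and
\[
(R^2-2D_\xi R)E_n\equiv r_n(r_n-2k_n-q_n\zeta)E_n=\al^2(1-\zeta)E_n .
\]
By \eqref{inv} we obtain the Riccati equation
\begin{equation}\label{riccati}
R^2-2D_\xi R\equiv\al^2(1-\zeta).
\end{equation}
Write $Re_n\equiv r_ne_n-\sum_{m>n}\e^{m-n}\tilde S_{mn}e_m$. Apply \eqref{riccati} to $e_n$ and take the coefficient of $\e^{m-n}e_m$:
\[
-(r_m+r_n-2k_m)\tilde S_{mn}+\sum_{n<l<m}\tilde S_{ml}\tilde S_{ln}=-\al^2\delta_{m,n+1}.
\]
Since $r_m-2k_m=q_m$, this is \eqref{rec}. Hence $\tilde S_{mn}=S_{mn}$.

(ii) Modulo $\bar\zeta^2$ only the terms with $b\le1$ in \eqref{inv} matter. They involve $E_j$ with $j\ge n-1\ge-1$, for which $k_j\ge0$ and $\kappa_j=k_j$. For such $j$, \eqref{GE} reads $GE_j=\nu D_\xi E_j$.
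\end{proof}

\section{The coupling coefficient}

\subsection{Proof of Theorem \ref{T4}}

Consider the symmetric operator
\[
H:=(\nu D_\xi-\sigma)A^{-1}(\nu D_\xi-\sigma)-G .
\]
If $(\cL-\im\sigma)(\eta,\psi)=(g_1,g_2)$, then $\chi:=\rho\eta$ satisfies $\im(\nu D_\xi-\sigma)\chi+G\psi=\rho g_1$ and $A\chi=\im(\nu D_\xi-\sigma)\psi-g_2$. Eliminating $\chi$ we get, for every smooth $f\in L^2_\mu$,
\begin{equation}\label{weak}
(\psi,Hf)=-(\rho g_1,f)-\im\big(A^{-1}g_2,(\nu D_\xi-\sigma)f\big).
\end{equation}

\noindent{\bf Step 1: a test function.}
Here $(\al,\mu,\sigma)\in\cN$ is independent of $\e$. Write $H=-d+\mathcal V$, where $de_n=d_ne_n$ and $\mathcal V=O(\e)$. Let $Q$ be the projection which removes the modes $e_0$ and $e_p$. The formal series $\sum_{j\ge0}(d^{-1}Q\mathcal V)^je_0$ solves $QHf=0$. Let $f=e_0+O(\e)$ be its Taylor polynomial of degree $p+2$, which is well defined by Lemma \ref{signs}. Then
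\begin{equation}\label{Hf}
Hf=\Phi_0e_0+\Phi_pe_p+O(\e^{p+3})\qquad\text{in }L^2_\mu,
\end{equation}
uniformly on $\cN$, with $\Phi_0,\Phi_p$ real. Here $\Phi_p$ is the Taylor polynomial of degree $p+2$ of
\begin{equation}\label{series}
\sum_{j\ge0}\big(\mathcal V(d^{-1}Q\mathcal V)^je_0,\,e_p\big).
\end{equation}
Only the monomials $\zeta^{p+b}\bar\zeta^b$ carry $e_0$ to $e_p$. So the coefficient of $\e^p$ can be computed modulo $\bar\zeta$, and that of $\e^{p+2}$ modulo $\bar\zeta^2$, while the other coefficients of $\Phi_p$ vanish.

Modulo $\bar\zeta$ we have $\nu\equiv A\equiv1$. By Lemma \ref{DN}(i), $\mathcal V$ then raises the index, with entries $\e^{m-n}S_{mn}$ for $0\le n<m\le p$. Thus the coefficient of $\e^p$ is \eqref{F0}, and
\[
\Phi_p=\e^p(F_0+\e^2F_2).
\]
The function $F_2$ so defined is a polynomial in $k_0$, $\sigma$ and finitely many $\kappa_j$ and $1/d_j$. Hence it is Lipschitz.

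\smallskip\noindent{\bf Step 2: the value of $F_2$ at the point \eqref{tip}.}
There Lemmas \ref{wave} and \ref{DN}(ii) give, for $n\ge0$ and some constants $C_n$,
\[
\mathcal Ve_n\equiv_2\e^2\Big(C_ne_n-(k_n-\sigma_*)(D_\xi-\sigma_*)\big[e^\zeta e_n\big]\Big).
\]
The right-hand side involves only modes $e_m$ with $m\ge n$, and it is divisible by $\e^2=\zeta\bar\zeta$. So all the terms with $j\ge1$ in \eqref{series} vanish modulo $\bar\zeta^2$. The term $j=0$ gives
\[
F_2=-\frac{(k_0-\sigma_*)(k_p-\sigma_*)}{p!}=\frac{p^2-1}{4\,p!},
\]
which is \eqref{F2}. Thus $F_2\simeq1$ near $(0,\mu_*,\sigma_*)$, and $|\al|\simeq1$ on the rest of $\cN$, provided $\cN$ is small. With Lemma \ref{signs} we conclude that, for small $\e$,
\begin{equation}\label{pos}
F_0+\e^2F_2\simeq\al^{2p}+\e^2\qquad\text{on }\cN .
\end{equation}

\noindent{\bf Step 3: comparison with $\fb$.}
Let $(\al,\mu)\in\cT^{(p)}(\e)$ with $k_0+k_p\ge0$, and let $\sigma=\fc=-\fa$. Then $(\al,\mu,\sigma)\in\cN$ for small $\e$, and
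\[
(\cL-\im\sigma)h_\pm=\pm\im\fb\,h_\mp,\qquad(\nu D_\xi-\sigma)f=-\Omega_0e_0+O(\e).
\]
We apply \eqref{weak} to $h_+$ and to $h_-$, and use \eqref{Hf}. With $\mathcal R:=|\e|(|\fb|+|\Phi_0|+|\Phi_p|)+|\e|^{p+3}$, this gives
\[
\frac{\Phi_p}{\sqrt{2\Omega_p}}=-\sqrt{2\Omega_0}\,\fb+O(\mathcal R),\qquad\Phi_0=O(\mathcal R).
\]
Hence $\fb=-\Phi_p(1+O(\e))/(2\sqrt{\Omega_0\Omega_p})+O(\e^{p+3})$. By \eqref{pos} the last term is $O(\e\Phi_p)$, and \eqref{b} follows. \qed

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}

\noindent{\bf Proof of Theorem \ref{T1}.}
By \eqref{b}, \eqref{pos} and the reflection symmetry, $|\fb|\simeq|\e|^p(\al^{2p}+\e^2)$ on all of $\cT^{(p)}(\e)$. There $\Re\lambda^{(p)}_+=|\fb|$ by \eqref{eig}, which proves \eqref{rate}. A common point of $\cM^{(p)}_\pm(\e)$ would satisfy $T=\fb=0$, which is impossible. Two disjoint simple closed curves with a common interior point are nested. So $\cU^{(p)}_\e$ is the annulus between them. \qed

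\smallskip\noindent{\bf Proof of Theorem \ref{T2}.}
Let $\al=0$. At $\e=0$ and $\mu=\mu_*$ we have
\[
\pa_\mu\frac T2=\frac{p}{p^2-1},\qquad\pa_\mu\frac{\fc-\fa}2=\frac{p^2}{p^2-1}.
\]
By Theorem \ref{known}, both functions are strictly increasing near $\mu_*$ for small $\e$, and $T$ has a unique zero $\mu_\e=\mu_*+O(\e^2)$ there. Let $y_\e=\sigma_*+O(\e^2)$ and $\beta$ be the values of $\frac12(\fc-\fa)$ and $|\fb|$ at $\mu_\e$. Since $F_0=0$ at $\al=0$ and $\Omega_0\Omega_p=\frac14(p^2-1)+O(\e^2)$, Theorem \ref{T4} gives
\[
\beta=\frac{\sqrt{p^2-1}}{4\,p!}\,|\e|^{p+2}(1+O(\e)).
\]
The Lipschitz constant of $\fb$ is $O(\e^p)$. So $2|\fb|-|T|$ decreases strictly as $\mu$ moves away from $\mu_\e$, and it is positive exactly on an interval of length $O(\beta)$. On this interval
\[
|\fb|=\beta\,(1+O(\e^p)),\qquad\frac T2=\frac{\Im\lambda^{(p)}_\pm-y_\e}{p}\,(1+O(\e^2)),\qquad(\Re\lambda^{(p)}_\pm)^2+\frac{T^2}4=\fb^2 .
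\]
This proves \eqref{ellipse}. The curve is simple and closed, because $\Im\lambda_\pm^{(p)}$ is strictly increasing in $\mu$ and $\Re\lambda^{(p)}_\pm$ vanishes only at the endpoints. \qed

\part{Stokes waves of any amplitude}\label{part2}

In this part we prove Theorem \ref{T3}. We fix a regular Stokes wave and place the lowest point of Definition \ref{def}(iii) at $x=0$. Then $\rho$ and $A$ are even, positive and real analytic. Constants may depend on the wave, but not on $\mu$ or $p$.

\section{Reduction to Hill's equation}

For $\vartheta\in[0,1]$ let $\cL_\vartheta$ be the operator $\cL(0,\mu)$ with $|D|$ replaced by $D_\vartheta:=(1-\vartheta)D+\vartheta|D|$. Thus $\cL_1=\cL(0,\mu)$, and $\cL_0$ is a differential operator. The substitution
\begin{equation}\label{subst}
(\rho\eta,\psi)=\exp\Big(\im\sigma\tau+\frac\im2\int_0^\tau A\,d\tau'\Big)\,\big(\hat v+\tfrac\im2v,\ v\big)
\end{equation}
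transforms the equation $\cL_0(\eta,\psi)=\im\sigma(\eta,\psi)$ into
\begin{equation}\label{hill}
\pa_\tau v=A\hat v,\qquad\pa_\tau\hat v=-(\sigma+\tfrac14A)v .
\end{equation}
With $s:=\int_0^\tau\sqrt A\,d\tau'$ and $v=A^{1/4}Y$, this is Hill's equation $-Y_{ss}+WY=\sigma Y$. The potential $W$ is real, smooth, even, independent of $\sigma$, and has period $L:=\int_0^P\sqrt A\,d\tau$.

Let $Y_1,Y_2$ be the solutions with data $(1,0)$ and $(0,1)$ at $s=0$. Let $M(\sigma)$ be the monodromy matrix and $\Delta$ its trace. By \eqref{subst}, the eigenvalues $\im\sigma$ of $\cL_0$ correspond to the zeros of the Evans function
\begin{equation}\label{evans}
\cE_\mu(\sigma):=\Delta(\sigma)-2\cos\Theta_\mu(\sigma),\qquad\Theta_\mu(\sigma):=2\pi\mu-P\sigma-\frac12\int_0^PA\,d\tau ,
\end{equation}
and the algebraic multiplicity equals the order of the zero \cite{Ga}.

We recall some classical facts \cite{MW,PT}. Since $W$ is even, $M_{11}=M_{22}$. One endpoint of the $p$-th spectral gap is the $p$-th zero $\sigma_p=(\pi p/L)^2+O(1)$ of $M_{12}$, which is simple. The other endpoint is a zero of $M_{21}$. The length of the gap is $\gamma_p=O(1)$. The bottom $\sigma_0<\sigma_1$ of the spectrum is a zero of $M_{21}$. Let $\mathsf m(\sigma,s)$ be the $(1,2)$ entry of the propagator from $s$ to $s+L$, so that $\mathsf m(\sigma,0)=M_{12}(\sigma)$. With $\mathsf E:=e^{L|\Im\sqrt\sigma|}$, as $\sigma\to\infty$,
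\begin{equation}\label{asy}
\Delta=2\cos L\sqrt\sigma+O(|\sigma|^{-1/2}\mathsf E),\qquad\mathsf m=\frac{\sin L\sqrt\sigma}{\sqrt\sigma}+O(|\sigma|^{-1}\mathsf E),\qquad M_{21}=O(|\sigma|^{1/2}\mathsf E).
\end{equation}
By Cauchy's estimates, for $|\Im\sigma|\le1$ and $\Lambda:=\Re\sigma$ large,
\begin{equation}\label{der}
\Delta'=O(\Lambda^{-1/2}),\qquad\Delta''=O(\Lambda^{-1}),\qquad M_{21}'=O(1).
\end{equation}
Likewise $|M_{12}'|\simeq|\Delta''|\simeq p^{-2}$ on the $p$-th gap for large $p$. Hence, if $\hat\sigma_p$ is the zero of $\Delta'$ in the closed gap,
\begin{equation}\label{height}
m_p:=(-1)^p\Delta(\hat\sigma_p)-2\simeq\gamma_p^2/p^2 .
\end{equation}

We now compare $\cL_1$ with $\cL_0$. They differ only on negative wave numbers, where eigenfunctions of high frequency are exponentially small.

\begin{lemma}\label{loc}{\bf (Localization)}
There are $\delta_1,C>0$ such that, for $\Lambda=\Re\sigma$ large, $|\Im\sigma|\le1$ and $\vartheta\in[0,1]$, every solution $h\in(H^1_\mu)^2$ of $\cL_\vartheta h=\im\sigma h$ satisfies
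\[
\|(\cL_0-\im\sigma)h\|_{L^2}\le C\Lambda e^{-\delta_1\Lambda}\|h\|_{L^2}.
\]
\end{lemma}

\begin{proof}
All norms are $L^2$ norms. Write $h=(\eta,\psi)$, $\chi=\rho\eta$, $J=1/\rho$ and $j_0=\min J>0$. The equations are
\begin{equation}\label{sys}
(\sigma J-D)\chi=-\im D_\vartheta\psi,\qquad(\sigma J-D)\psi=\im JA\chi .
\end{equation}
Let $K:=j_0\Lambda/4$, and let $\Pi$ be the projection on the wave numbers $k\le K$. Consider the weight $\varpi(k):=\theta\min\{K,\max(K-k,0)\}$, which is $\theta$-Lipschitz. For an analytic periodic function $g$ put $g^\varpi:=e^{\varpi(D)}ge^{-\varpi(D)}$. Then $\|g^\varpi-g\|\le\sum_j|g_j|(e^{\theta|j|}-1)$ in operator norm. We fix $\theta>0$ so small that this sum is finite for $g=JA$ and at most $j_0/4$ for $g=J$.

Let $B:=\Pi(\sigma J^\varpi-D)\Pi$. For $f=\Pi f\in H^1_\mu$ and $\Lambda$ large we have $\Re(Bf,f)\ge\frac14j_0\Lambda\|f\|^2$. So $\Lambda\|f\|\le C\|Bf\|$, and then also $\|Df\|\le\|Bf\|+C\Lambda\|f\|\le C\|Bf\|$.

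Put $\tilde\chi:=\Pi e^{\varpi(D)}\chi$ and $\tilde\psi:=\Pi e^{\varpi(D)}\psi$. Apply $\Pi e^{\varpi(D)}$ to \eqref{sys}, and note that $\varpi=0$ on the range of $1-\Pi$. We obtain
\[
\Lambda\|\tilde\chi\|\le C\big(\|D\tilde\psi\|+\Lambda\|h\|\big),\qquad\|D\tilde\psi\|\le C\big(\|\tilde\chi\|+\Lambda\|h\|\big).
\]
For large $\Lambda$ this implies $\|D\tilde\psi\|\le C\Lambda\|h\|$. Since $\varpi(k)=\theta K$ for $k\le0$,
\[
\|(\cL_0-\im\sigma)h\|=\|(D-D_\vartheta)\psi\|\le2e^{-\theta K}\|D\tilde\psi\|.\qedhere
\]
\end{proof}

\begin{proposition}\label{transfer}{\bf (Counting eigenvalues)}
There are $\delta_0,\Lambda_0>0$ with the following property. Let $\mathcal S:=\{\Re\sigma\ge\Lambda_0,\ |\Im\sigma|\le1\}$. If $\sigma\in\mathcal S$ and
\begin{equation}\label{lower}
|\cE_\mu(\sigma)|\ge e^{-\delta_0\Re\sigma},
\end{equation}
then $\im\sigma$ is not in the spectrum of $\cL(0,\mu)$. If \eqref{lower} holds on the boundary of a disc $\mathcal D\subset\mathcal S$, then the number of eigenvalues of $\cL(0,\mu)$ in $\im\mathcal D$ equals the number of zeros of $\cE_\mu$ in $\mathcal D$, with multiplicities.
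\end{proposition}

\begin{proof}
The equation $(\cL_0-\im\sigma)h=g$ is a first order system. By \eqref{subst}, its propagator over at most one period is $O(\Lambda^{1/2})$, and its monodromy matrix $\mathsf M$ satisfies $|\det(\mathsf M-e^{2\pi\im\mu})|\simeq|\cE_\mu(\sigma)|$. Variation of constants and Cramer's rule give
\[
\|h\|_{L^2}\le C\Lambda^{2}\big(1+|\cE_\mu(\sigma)|^{-1}\big)\|(\cL_0-\im\sigma)h\|_{L^2}.
\]
Take $\delta_0=\delta_1/2$ and $\Lambda_0$ large. Then \eqref{lower} and Lemma \ref{loc} show that $\cL_\vartheta-\im\sigma$ is injective for all $\vartheta\in[0,1]$.

Up to a compact operator from $(H^1_\mu)^2$ to $(L^2_\mu)^2$, this operator is triangular with $\rho\pa_x$ on the diagonal. So it is Fredholm of index zero, and hence invertible. The Riesz projections of $\cL_\vartheta$ associated with $\im\mathcal D$ are therefore defined for all $\vartheta$, have finite rank and depend continuously on $\vartheta$. So their rank is constant.
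\end{proof}

\section{Lower bounds for the gaps}

The main result of this section is the following.

\begin{proposition}\label{gaps}
For every $\delta>0$ there are infinitely many $p$ such that $\gamma_p\ge e^{-\delta p^2}$.
\end{proposition}

We first prove the version of the McKean--Trubowitz identity \cite{MT} that we need. Set $v_0:=A^{1/4}Y_1(\sigma_0,\cdot)$, and $v_p:=A^{1/4}Y_2(\sigma_p,\cdot)$ for $p\ge1$. These functions give nonzero solutions $(v_p,\hat v_p)$ of \eqref{hill} with $\sigma=\sigma_p$, whose data at $\tau=0$ are bounded in $p$.

\begin{lemma}\label{squares}{\bf (Sum of squares)}
There are real numbers $\omega_p$, with $\omega_0=1$ and $|\omega_p|\le C\gamma_p$ for $p\ge1$, such that
\begin{equation}\label{MT}
\sqrt{A(\tau)}=\sum_{p\ge0}\omega_p\,v_p(\tau)^2\qquad\text{for all }\tau\in\R .
\end{equation}
\end{lemma}

\begin{proof}
The propagator from $s$ to $s+L$ is the conjugate of $M$ by the fundamental matrix at $s$. As $M_{11}=M_{22}$, we get $\mathsf m(\sigma,s)=M_{12}Y_1(\sigma,s)^2-M_{21}Y_2(\sigma,s)^2$. By \eqref{asy}, $\mathsf m/M_{12}\to1$ uniformly on the circles $|\sigma|=(\pi(n+\frac12)/L)^2$ as $n\to\infty$. The residue theorem gives
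\[
\frac{\mathsf m(\sigma,s)}{M_{12}(\sigma)}=1-\sum_{p\ge1}\frac{M_{21}(\sigma_p)}{M_{12}'(\sigma_p)(\sigma-\sigma_p)}\,Y_2(\sigma_p,s)^2 .
\]
At $\sigma=\sigma_0$ the left-hand side is $Y_1(\sigma_0,s)^2$. Multiplying by $\sqrt A$, we obtain \eqref{MT} with
\[
\omega_p=\frac{M_{21}(\sigma_p)}{M_{12}'(\sigma_p)(\sigma_0-\sigma_p)} .
\]
The denominator has modulus $\simeq1$. The numerator is $O(\gamma_p)$ by \eqref{der}, since $M_{21}$ vanishes at the other endpoint of the gap.
\end{proof}

Next we continue $A$ below the trough. The use of Bernoulli's law as a complex differential equation goes back to Lewy \cite{Le}. Put $\phi(y):=Z'(-\im y)$ for $y\ge0$.

\begin{lemma}\label{ray}{\bf (Below the trough)}
As a function of $\tau$, the coefficient $A$ extends holomorphically to a neighborhood of the ray $\{-\im t:\ t\ge0\}$. There are $\theta>0$ and a diffeomorphism $t\mapsto y(t)$ of $[0,\infty)$ such that $a(t):=A(-\im t)$ and $\phi=\phi(y(t))$ satisfy
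\begin{equation}\label{decay}
a=\frac\phi c+\frac1\phi\frac{d\phi}{dt},\qquad|a-1/c|+|\phi-1|\le C\,\mathsf e(t),\qquad\mathsf e(t):=\exp(-e^{\theta t}).
\end{equation}
Moreover $\phi(0)<1$.
\end{lemma}

\begin{proof}
By symmetry $\phi$ is real. It does not vanish, and $|\phi-1|+|\phi'|\le Ce^{-y}$, so $\phi>0$. The function $1/Z'$ is a nonconstant holomorphic function of $e^{-\im w}$ in the closed unit disc, equal to $1$ at the center. By Bernoulli's law, its modulus on the boundary is maximal at $w=0$. The maximum principle gives $\phi(0)<1$, and $\phi(0)<\phi(y)$ for $y>0$.

By \eqref{ode}, the continuation $r(y):=\rho(-\im y)$ solves
\[
c\,r'=\phi-\frac{c}{r\phi},\qquad r(0)=\frac c{\phi(0)^2}.
\]
We rewrite this equation as
\[
c\,(r-r(0))'=\Big(\phi-\frac{\phi(0)^2}{\phi}\Big)+\frac{c}{\phi\,r\,r(0)}\,(r-r(0)).
\]
The first term on the right is nonnegative, so $r\ge r(0)$ as long as the solution exists. Therefore $\phi-\phi(0)^2/\phi\le cr'\le\phi$. It follows that $r$ exists and is real analytic on $[0,\infty)$. Since the lower bound tends to $1-\phi(0)^2>0$, we have $r\simeq1+y$.

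Along the ray $w=-\im y$ the Lagrangian time is $\tau=-\im t$, where $t=\int_0^ydy'/r\simeq\log(1+y)$. By \eqref{rhoA}, the continuation of $A$ is $a=\phi/c+r\phi'/\phi$, which is the identity in \eqref{decay}. It is real analytic in $t\in[0,\infty)$. Finally $|a-1/c|+|\phi-1|\le C(1+y)e^{-y}$ and $y\ge e^{t/C}-1$, which gives the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gaps}]
Suppose, by contradiction, that $\gamma_p\le e^{-\delta p^2}$ for all large $p$. Then $|\omega_p|\le Ce^{-\delta p^2}$ for all $p$. In this proof constants may depend on $\delta$.

\smallskip\noindent{\bf Step 1: continuation of \eqref{MT}.}
By \eqref{hill} and Lemma \ref{ray}, all the $v_p$ extend to a simply connected neighborhood of the ray. Gronwall's inequality in the norm $|(v,\hat v)|_p:=|v|+|\hat v|/(1+p)$ gives $|v_p|\le Ce^{Cp}$ on each compact subset. So $\Sigma:=\sum_p\omega_pv_p^2$ is holomorphic there, and $\Sigma^2=A$ by \eqref{MT}. By \eqref{decay} there is $\ell\in\{\pm c^{-1/2}\}$ such that
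\begin{equation}\label{Sigma}
|\Sigma(-\im t)-\ell|\le C\,\mathsf e(t),\qquad t\ge0 .
\end{equation}

\noindent{\bf Step 2: comparison with constant coefficients.}
The vector $\mathbf v_p(t):=(v_p,-\im\hat v_p)(-\im t)$ solves
\begin{equation}\label{vec}
\mathbf v_p'=\begin{pmatrix}0&a(t)\\\sigma_p+\frac14a(t)&0\end{pmatrix}\mathbf v_p .
\end{equation}
Let $N_p$ be this matrix with $a(t)$ replaced by $1/c$. In the norm $|\cdot|_p$ both matrices are $O(1+p)$, and their difference is $O((1+p)\mathsf e(t))$. So $\mathbf z_p(t):=e^{-tN_p}\mathbf v_p(t)$ solves a linear system with integrable coefficients, and it has a limit $\mathbf z_p^\infty\ne0$. Moreover
\[
|\mathbf z_p'(t)|_p\le C(1+p)\,e^{C(1+p)t}\,\mathsf e(t).
\]
For every $\delta'>0$ we have $C(1+p)|t|\le\delta'p^2+C_{\delta'}(1+|t|^2)$. Therefore
\begin{equation}\label{approx}
\begin{aligned}
|\mathbf v_p(t)-e^{tN_p}\mathbf z_p^\infty|_p&\le Ce^{\delta p^2/4}\,\mathsf e(t)^{1/2}&&\text{for }t\ge0,\\
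|e^{tN_p}\mathbf z_p^\infty|_p&\le Ce^{\delta p^2/4}\,e^{C|t|^2}&&\text{for }t\in\C .
\end{aligned}
\end{equation}
Let $f_p(t)$ be the first component of $e^{tN_p}\mathbf z_p^\infty$. It is a nonzero solution of $f_p''=\beta_p^2f_p$, where the real numbers $\beta_p^2:=\sigma_p/c+1/(4c^2)$ increase strictly to $+\infty$.

By \eqref{approx}, the function $\Psi:=\sum_p\omega_pf_p^2-\ell$ is entire, of order at most $2$. By \eqref{Sigma} and \eqref{approx},
\[
|\Psi(t)|\le C\,\mathsf e(t)^{1/4},\qquad t\ge0 .
\]
A nonzero entire function of order at most $2$ has modulus at least $e^{-R^3}$ on arbitrarily large circles $|t|=R$, see \cite[\S8.7]{Ti}. Hence $\Psi$ vanishes identically.

\smallskip\noindent{\bf Step 3: only the ground state is left.}
If $\beta_p\ne0$, then $f_p=c_p^+e^{\beta_pt}+c_p^-e^{-\beta_pt}$ with $(c_p^+,c_p^-)\ne(0,0)$ and $|c_p^\pm|\le Ce^{\delta p^2/4}$. We restrict the identity $\Psi=0$ to the imaginary axis.

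The terms with $\beta_p^2>0$ form an absolutely convergent trigonometric series, which is bounded. The remaining terms are finitely many. They consist of exponentials with distinct nonzero real rates and a polynomial. Their sum is bounded, so these exponentials have zero coefficients and the polynomial is constant. Taking means against $e^{\mp2\beta_pt}$ shows that the nonconstant terms of the trigonometric series vanish too.

Thus $\omega_p(c_p^\pm)^2=0$, and so $\omega_p=0$, whenever $\beta_p\ne0$. Since $\omega_0=1$, we must have $\beta_0=0$. Then $\beta_p\ne0$ and $\omega_p=0$ for every $p\ge1$.

\smallskip\noindent{\bf Step 4: contradiction.}
We now have $\sigma_0=-1/(4c)$ and $a(t)=v_0(-\im t)^4$, and $f_0$ is a constant with $f_0^4=1/c$. So \eqref{vec} for $p=0$ is an autonomous polynomial system, and $\mathbf z_0^\infty=(f_0,0)$ is an equilibrium. By \eqref{approx}, $\mathbf v_0(t)$ approaches it faster than any exponential. By Gronwall's inequality, only the constant solution can do so. Hence $a(t)=1/c$ for all $t$.

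Then \eqref{decay} gives $d\phi/dt=\phi(1-\phi)/c$, while $\phi\to1$ faster than any exponential. For the same reason $\phi$ is identically $1$. This contradicts $\phi(0)<1$.
\end{proof}

\section{Proof of Theorem \ref{T3}}

Let $b_p$ be the zero of $\Delta$ between the $p$-th and the $(p+1)$-th gap, and set
\[
\mathcal B_p:=\{0<\Re\lambda<1,\ b_{p-1}<\Im\lambda<b_p\}.
\]
Below, $p$ is always large.

\smallskip\noindent{\bf Step 1: unstable eigenvalues.}
Let $0<\delta<\delta_0$. By Proposition \ref{gaps} and \eqref{height}, there are infinitely many $p$ with $m_p\ge e^{-\delta\hat\sigma_p/2}$. Also $m_p\to0$. For such a $p$, choose $\mu$ so that $\Theta_\mu(\hat\sigma_p)=p\pi$. By \eqref{evans} and \eqref{der},
\[
(-1)^p\cE_\mu(\hat\sigma_p+z)=m_p+P^2z^2+O\big(|z|^2p^{-2}+|z|^4\big),\qquad|z|\le1 .
\]
Let $z_p:=-\im\sqrt{m_p}/P$. On the circle $|z-z_p|=\frac12|z_p|$ we have $|m_p+P^2z^2|\ge\frac34m_p$, and the remainder is $o(m_p)$. So \eqref{lower} holds on this circle, and by Rouch\'e's theorem $\cE_\mu$ has one zero inside it. By Proposition \ref{transfer}, $\cL(0,\mu)$ has an eigenvalue $\lambda\in\mathcal B_p$ with
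\[
\Re\lambda\ge\frac{\sqrt{m_p}}{2P}\ge e^{-\delta\Im\lambda}.
\]

\noindent{\bf Step 2: separation.}
We show that, for every $\mu$, no eigenvalue $\lambda=\im\sigma$ with $\Re\lambda>0$ lies on $\pa\mathcal B_p$.

If $|\Im\sigma|=1$, then $2\cos\Theta_\mu(\sigma)$ lies on a fixed ellipse, at positive distance from $[-2,2]$. By \eqref{asy}, the distance of $\Delta(\sigma)$ from $[-2,2]$ tends to zero. So \eqref{lower} holds, and $\im\sigma$ is not an eigenvalue.

In the rectangle $|\Re\sigma-b_p|\le2$, $|\Im\sigma|\le1$, we have $\cE_\mu=-2\cos\Theta_\mu+O(1/p)$ by \eqref{der}. The zeros of $\cos\Theta_\mu$ are real, simple and spaced by $\pi/P$. Surround them by open discs of radius $\min(1,1/P)$. Outside these discs, \eqref{lower} holds in the rectangle. So an eigenvalue $\im\sigma$ with $\Re\sigma=b_p$ and $|\Im\sigma|\le1$ has $\sigma$ in one of the discs. By Rouch\'e's theorem and Proposition \ref{transfer}, this disc corresponds to exactly one eigenvalue. By the symmetry $\lambda\mapsto-\bar\lambda$, that eigenvalue is purely imaginary. The same argument applies at $b_{p-1}$.

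\smallskip

Hence each eigenvalue found in Step 1 belongs to a connected component of the unstable spectrum which is contained in $\mathcal B_p$. The boxes $\mathcal B_p$ are bounded, disjoint and tend to infinity. This proves Theorem \ref{T3}. \qed

\end{document}
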